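\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\par\medskip\noindent}
\newcommand{\sm}{\setminus}

\title{Minimum degree seven forces a $K_6$ minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph with no $K_6$ minor can have minimum degree six, and by Mader's theorem it cannot have minimum degree eight. Bar\'at, Joret and Wood asked in 2011 whether seven is possible, and Chudnovsky, Scott, Seymour and Spirkl conjectured that it is not. We prove this conjecture. It follows that graphs with no $K_6$ minor are $6$-degenerate and $7$-choosable, and that every $7$-connected graph has a $K_6$ minor.
\end{abstract}

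\section{Introduction}

How large must the minimum degree of a graph be to force a $K_t$ minor? (Graphs here are finite and simple.) For $t\le 4$ the answer is $t-1$, and for $t=5$ it is six, by Wagner's theorem~\cite{wagner}. For $t=6$, Mader~\cite{mader} proved in 1968:

\begin{thm}\label{mader}
A graph with $n\ge 4$ vertices and no $K_6$ minor has at most $4n-10$ edges.
\end{thm}

So minimum degree eight suffices. Six does not, as we see by adding a universal vertex to the icosahedron. Bar\'at, Joret and Wood~\cite{BJW} asked about the remaining value. Chudnovsky, Scott, Seymour and Spirkl~\cite{CSSS} showed that six suffices for bipartite graphs, and conjectured that seven suffices in general. We prove their conjecture:

\begin{thm}\label{main}
If a non-null graph has no $K_6$ minor, then one of its vertices has degree at most six.
\end{thm}

Greedy colouring now answers a second question from~\cite{BJW}, where the best upper bound recorded is eight:

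\begin{thm}
Every graph with no $K_6$ minor is $7$-choosable.
\end{thm}

J{\o}rgensen~\cite{jorgensen} conjectured that a $6$-connected graph with no $K_6$ minor has a vertex whose deletion leaves a planar graph. Kawarabayashi, Norin, Thomas and Wollan~\cite{KNTW} proved this for sufficiently large graphs, and Kawarabayashi and Simon~\cite{KS} have recently proposed an approach to the general case. The conjecture predicts that all $7$-connected graphs have $K_6$ minors, and \ref{main} confirms this. We do not settle J{\o}rgensen's conjecture, nor the conjecture of~\cite{CSSS} about $6$-regular graphs.

For the induction we need a slightly stronger statement.

\begin{thm}\label{clique}
Let $G$ have no $K_6$ minor, and let $K\ne V(G)$ be a clique of $G$, possibly empty. Then some vertex outside $K$ has degree at most six.
\end{thm}

Since \ref{mader} is sharp even for $6$-connected graphs, counting edges will not prove this. We contract a growing connected set to a single vertex $s$, a device that goes back to Mader~\cite{mader}, and study the rest of the graph. Only neighbours of $s$ lose degree, and we choose the contractions so that very few have degree below five in the rest. Eventually the rest is nonplanar and $s$ has three pairwise adjacent neighbours. From then on, the tripods of Robertson, Seymour and Thomas~\cite{RST} force the neighbourhood of $s$ to be very sparse. Euler's formula then shows that the rest cannot become planar, and so the process can never stop.

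\section{Definitions, and four known results}

For $Y\subseteq V(G)$, the {\em neighbours} of $Y$ are the vertices outside $Y$ with a neighbour in $Y$, and $\partial Y$ is the set of them. Two disjoint sets {\em touch} if some edge joins them. A {\em $t$-cluster} consists of $t$ disjoint, nonempty, connected sets that pairwise touch. It is {\em rooted} at a set $Z$ of size $t$ if each of its members contains a vertex of $Z$. A {\em $k$-cut} is a set of $k$ vertices whose deletion leaves at least two components. To {\em slide} a clique onto a set $T$ is to contract $|T|$ disjoint paths from the clique to $T$, making $T$ a clique. When $|T|=3$ we can slide a cycle in the same way.

In a $3$-connected plane graph, the face boundaries are the induced nonseparating cycles, and three vertices share at most one face. With $d(x)$ denoting degree and $|f|$ the length of a face, Euler's formula gives
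\begin{equation}\tag{E}
\sum_x(6-d(x))=12+2\sum_f(|f|-3).
\end{equation}

We need four known results. The first is a special case of~\cite[(2.6)]{RST}.

\begin{thm}\label{RST4}
Let $Z\subseteq V(G)$ with $|Z|=4$, and suppose that every nonempty subset of $V(G)\sm Z$ has at least four neighbours. Then one of the following holds:
\begin{itemize}
\item some $4$-cluster is rooted at $Z$;
\item $G$ can be drawn in the plane with $Z$ on the infinite face;
\item there are vertices $p,q$ and distinct $z_1,z_2\in Z\sm\{p,q\}$ such that each $z_i$ is the only vertex of $Z$ in its component of $G\sm\{p,q\}$.
\end{itemize}
\end{thm}

The second is due to Fabila-Monroy and Wood~\cite[Theorems 6, 8 and 9]{FW}.

\begin{thm}\label{FW}
Let $G$ be $3$-connected, and let $Z$ be a set of four vertices at which no $4$-cluster is rooted. Then $G$ is a spanning subgraph of a graph obtained from a plane graph containing $Z$ by adding, for each triangular face, a possibly empty clique complete to its three vertices. If $G$ is planar or $4$-connected, then $G$ is planar and $Z$ lies on one face.
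\end{thm}

The third follows from~\cite[(3.4) and (3.5)]{RST}; see also~\cite{KS}.

\begin{thm}\label{tripod}
If $\Delta$ is a triangle of a $4$-connected nonplanar graph $G$, then there are two disjoint connected subsets of $V(G)\sm\Delta$, each having all three vertices of $\Delta$ as neighbours.
\end{thm}

The last is a standard form of Wagner's theorem~\cite{wagner}.

\begin{thm}\label{wagner}
A $3$-connected nonplanar graph with no $K_5$ minor either is the cubic eight-vertex Wagner graph, or has a $3$-cut leaving at least three components.
\end{thm}

\section{Lemmas about marked graphs}

A {\em pair} $(H,N)$ consists of a graph $H$ and a set $N$ of {\em marked} vertices. An edge or triangle is marked if all its vertices are. Let $H^N$ be obtained by adding a vertex $s$ with neighbour set $N$. The pair is {\em safe} if $H^N$ has no $K_6$ minor. A marked vertex is {\em special} if it has at least three marked neighbours or lies in a marked triangle, and otherwise it is {\em plain}. To {\em absorb} $v\in N$ is to mark its neighbours and delete it. This corresponds to contracting $sv$, and so preserves safety.

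Let $H$ be $3$-connected. A {\em lobe} is the vertex set of a component left by a $3$-cut. The {\em torso} of a lobe $Y$ is obtained from $H[Y\cup\partial Y]$ by making $\partial Y$ a triangle. If $Y$ is a minimal lobe and $|Y|\ge2$, its torso is $4$-connected.

A {\em core} of $H$ is a $4$-connected nonplanar graph obtained by deleting some disjoint, pairwise nontouching lobes (possibly none), and making each of their neighbour sets a triangle. These triangles are the {\em seams}. If $H$ has a $K_5$ minor then it has a core: split repeatedly along $3$-cuts, keeping a side with a $K_5$ minor. The torso of a minimal lobe is a core whenever it is nonplanar.

A lobe $Y$ is {\em good} in $(H,N)$ if $H^N[Y\cup\partial Y\cup\{s\}]$ has a $4$-cluster rooted at $\partial Y\cup\{s\}$. When we pass from a pair to a core, we keep the old marks and also mark the seams. If the pair is safe and all lobes are good, the new pair is safe. Vertices in seams become special. Every other vertex of the core keeps all its neighbours, and stays special if it was special.

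Our first lemma is close to the use of \ref{RST4} by Norin and Totschnig~\cite{NT}.

\begin{thm}\label{rooted}
Let $V(G)$ be the disjoint union of $Y\neq\emptyset$ and $Z$, where $|Z|=4$ and every nonempty subset of $Y$ has at least four neighbours. Suppose that all vertices in $Y$ have degree at least five, at most five of them have degree five, and no two of the latter have the same closed neighbourhood. Then some $4$-cluster is rooted at $Z$.
\end{thm}
\Proof
Let $Y_0$ be a minimal nonempty subset of $Y$ with exactly four neighbours. By Menger's theorem there are four disjoint paths from $Z$ to $\partial Y_0$, so we may assume that $Y=Y_0$. Since $|Y|\ge2$, minimality implies that each vertex of $Z$ has at least two neighbours in $Y$. Delete the edges inside $Z$ and apply \ref{RST4}.

In the planar outcome there are at most $3|Y|+1$ edges, and at least eight of them meet $Z$. So the degrees in $Y$ sum to at most $6|Y|-6$, a contradiction. In the third outcome, the component containing $z_i$ is $\{z_i\}$, since the rest of it would have at most three neighbours. Hence $p,q\in Y$, and $Y\sm\{p,q\}$ has at most four neighbours and is therefore empty. Then $p,q$ have degree five and the same closed neighbourhood, a contradiction. This proves \ref{rooted}.~\bbox

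\begin{thm}\label{good}
Let $(H,N)$ be a pair with $H$ $3$-connected. A lobe $Y$ is good if it meets a marked triangle. It is also good if all of the following hold:
\begin{itemize}
\item every lobe included in $Y$ contains a marked vertex;
\item in $Y$, unmarked vertices have degree at least six and marked vertices have degree at least four;
\item at most five vertices in $Y$ have degree four, and no two plain vertices among them are adjacent.
\end{itemize}
\end{thm}
\Proof
In the first case, slide the triangle onto $\partial Y$. In the second, \ref{rooted} applies with $Z=\partial Y\cup\{s\}$ unless two marked vertices of degree four in $Y$ have the same closed neighbourhood. One of these two is then special, so they lie in a marked triangle. This proves \ref{good}.~\bbox

A face is {\em long} if its length is at least four. The next lemma is the form of Euler's formula that we use most.

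\begin{thm}\label{euler}
Let $J$ be a $2$-connected plane graph and $L\subseteq V(J)$. Let $b(x)=2d(x)-14$ for $x\notin L$, and $b(x)=3d(x)-14-t(x)$ for $x\in L$, where $t(x)$ is the number of neighbours of $x$ in $L$. There are numbers $c(f)\ge0$ such that
$$\sum_x b(x)+\sum_f c(f)=-28.$$
A triangular face with all or none of its vertices in $L$ has $c(f)=1$. A long face with $\ell$ vertices in $L$ has $c(f)\ge \ell+2$ and $c(f)\ge\frac32\ell+\frac72(|f|-4)$.
\end{thm}
\Proof
Let $f$ have $2r(f)$ edges with exactly one end in $L$, and set $c(f)=5|f|-14-r(f)$. If $J$ has $n$ vertices, $m$ edges and $k$ faces, then
$$\sum b(x)=4m-14n+\sum r(f),\qquad \sum c(f)=10m-14k-\sum r(f).$$
The total is $14(m-n-k)=-28$. The other claims follow from $r(f)\le\min(\ell,|f|-\ell)$. This proves \ref{euler}.~\bbox

The next lemma is a variant of the tripod analysis in~\cite[section 3]{RST}. We prove the form that we need.

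\begin{thm}\label{skeleton}
Let $(H,N)$ be safe, with $H$ $4$-connected and nonplanar and $|N|\ge5$, and let $\Delta$ be a marked triangle. There is an induced subgraph $F$ containing $N$, such that $X=V(H)\sm V(F)$ is connected, every vertex of $F$ has a neighbour in $X$, and one of the following holds:
\begin{itemize}
\item $F$ is a subdivision of $K_4$;
\item $F$ is a subdivision of the prism, with neither triangle subdivided;
\item some $a\in\Delta$ has degree at least four in $F$, and $F\sm a$ is a cycle.
\end{itemize}
\end{thm}
\Proof
Call a connected subset of $V(H)\sm\Delta$ {\em full} if all vertices of $\Delta$ are its neighbours. Since $H\sm\Delta$ is connected, two disjoint full sets extend to a partition of $V(H)\sm\Delta$ into two touching full sets. By safety they do not both meet $N$. So by \ref{tripod} there is such a partition $(U,X)$ with $N\sm\Delta\subseteq U$. Choose one with $U$ minimal, and let $A=U\cap\partial X$.

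\step{1}{If $x\in A$, then no component of $H[U\sm\{x\}]$ is full.}
Suppose that $U_0$ is a full component. The set $W=U\sm U_0$ is connected and touches both $X$ and $U_0$. By minimality $U_0$ does not meet $N$, so $N\sm\Delta\subseteq W$. By safety, $H\sm\Delta$ does not contain disjoint paths from $N\sm\Delta$ to $X$ and to $U_0$. Apply Menger's theorem with $X$ and $U_0$ contracted. It gives $z\in W$ separating $N\sm\Delta$ from $X\cup U_0$ in $H\sm\Delta$.

Since $|N|\ge5$, some component $W_0\subseteq W$ of $H\sm(\Delta\cup\{z\})$ meets $N$. It is full by $4$-connectivity. Its complement in $H\sm\Delta$ is connected and includes $X$, so is full too. This contradicts the minimality of $U$, and proves (1).

\medskip
Suppose that $W$ is a component of $H[U\sm A]$. For each $x\in A\cap\partial W$, choose $\delta(x)\in\Delta$ with no neighbour in the component of $H[U\sm\{x\}]$ including $W$. Then $\delta(x)\notin\partial W$. A shortest path in $U$ from $W$ to a neighbour of $\delta(x)$ has only one vertex in $\partial W$, and this must be $x$. So $\delta$ is injective and $|\partial W|\le3$, which is impossible. Thus $A=U$.

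By (1), each non-cutvertex of $H[U]$ is the only neighbour in $U$ of some vertex of $\Delta$. So $H[U]$ has at most three non-cutvertices, and is therefore a path, a subdivided claw, or a triangle with a possibly trivial path attached at each vertex. In each case $F=H[U\cup\Delta]$ is as required. This proves \ref{skeleton}.~\bbox

We call $F$ a {\em skeleton}. It is always a subdivision of a $3$-connected graph. If a marked vertex $a$ has four marked neighbours, the third outcome holds for $a$. In that case we call $F\sm a$ the {\em rim}, and every marked triangle consists of $a$ and an edge of the rim.

\section{Finding a candidate}

A pair $(H,N)$ is {\em sound} if it is safe, $H$ is $4$-connected, and all unmarked vertices have degree at least seven. A marked vertex has {\em weight} $-3$, $-1$ or $1$, according as its degree is four, five or at least six. Let $w$ be the total weight. A special vertex is {\em ripe} if it has degree five and has two plain neighbours of degree five.

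A {\em candidate of type I} is a sound pair with no marked triangle, such that:
\begin{itemize}
\item[(A1)] at most one vertex has degree four, and if it is plain, it has at most one neighbour of degree five;
\item[(A2)] no cycle consists of plain vertices of degree at most five;
\item[(A3)] either $w\ge-6$, or no vertex has degree four and $w+\min(2,\rho)\ge-6$, where $\rho$ is the number of ripe vertices.
\end{itemize}
A {\em candidate of type II} is a sound pair with a marked triangle and with $H$ nonplanar, such that:
\begin{itemize}
\item[(B1)] at most one plain vertex has degree four, and it has at most one plain neighbour of degree five;
\item[(B2)] no marked vertex has six neighbours of degree four.
\end{itemize}
A candidate is {\em minimal} if no candidate of either type has fewer vertices. In this section we show that a counterexample to \ref{clique} yields a candidate. The later sections show that there is no minimal candidate.

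A {\em pocket} of $G$ is a nonempty set $Y$ of vertices of degree at least seven, such that $|\partial Y|\le5$ and $G\sm Y$ is connected.

\begin{thm}\label{pocket}
Let $G$ be $4$-connected with no $K_6$ minor, and let $Y_0$ be a pocket. Suppose that some four-vertex clique is disjoint from $Y_0$, or that some pocket is disjoint from $Y_0$ and does not touch it. Then there is a candidate with at most $|Y_0|+3$ vertices.
\end{thm}
\Proof
Let $Y\subseteq Y_0$ be a minimal pocket.

\step{1}{Every nonempty proper subset $Y'$ of $Y$ has more than $|\partial Y|$ neighbours.}
We may assume that $|\partial Y'|\le5$. The complement of the component of $G\sm Y'$ including $G\sm Y$ is a pocket, and so equals $Y$. Hence $\partial Y'$ includes $\partial Y$ and also meets $Y\sm Y'$. This proves (1).

\medskip
There is a $4$-cluster in $G\sm Y$ rooted at four vertices of $\partial Y$. If the clique exists, we slide it. Otherwise, take the second pocket $Y_2$ minimal, and take four disjoint paths from $\partial Y_2$ to $\partial Y$, with set of first vertices $Z$. By (1) for $Y_2$, we may apply \ref{rooted} to $G[Y_2\cup Z]$, and extend the cluster along the paths.

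Extend the cluster to a partition of $G\sm Y$. Let $S$ be the part with two vertices of $\partial Y$ if $|\partial Y|=5$, and any part otherwise. Contract $S$ to $s$, and the other three parts to a triangle. This gives $H^N$ for a safe pair $(H,N)$, and $H$ is $4$-connected by (1).

Let $A$ be the set of vertices in $Y$ with two neighbours in $S$. In $H$ these have degree at least five, and the other vertices of $Y$ have degree at least six. It remains to show that $H$ is nonplanar. If it is planar, then $|A|\ge6$ by (E). Split $S$ into two touching connected sets, each meeting $\partial Y$. We see that no $4$-cluster of $H$ is rooted in $A$, so $A$ lies on one face by \ref{FW}. Now (E) gives $6+|A|\ge12+2(|A|-3)$, a contradiction. This proves \ref{pocket}.~\bbox

\begin{thm}\label{start}
If $G,K$ is a counterexample to \ref{clique}, then there is a candidate with fewer vertices than $G$.
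\end{thm}
\Proof
Suppose not, and choose $G$ as small as possible. Then $G\sm K$ is connected and has all of $K$ as neighbours, so $|K|\le4$. Enlarge $K$ as far as possible subject to $|K|\le4$.

The graph $G$ is $(|K|+1)$-connected. Otherwise, take a smallest cut $T$, keep a component of $G\sm T$ disjoint from $K$, and slide $K$ onto $T$; this gives a smaller counterexample. If $|K|=4$, delete a vertex of $K$ and mark its neighbours. All vertices outside the remaining triangle have degree at least six, so by (E) we have a candidate of type II. If $|K|\le2$, then $K$ is an edge in no triangle, and we can contract it.

So $K=\{k_1,k_2,k_3\}$, and no vertex is adjacent to all of $K$. The ends of each edge between $K$ and $V(G)\sm K$ have a common neighbour outside $K$, since otherwise we could contract the edge. Let $H=G\sm K$ and $N=\partial K$. Let $A_i$ be the set of vertices of $H$ adjacent to both vertices of $K\sm\{k_i\}$, and let $A=A_1\cup A_2\cup A_3$. In $H$, the vertices of $A$ have degree at least five and the others have degree at least six.

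By \ref{pocket}, $H$ is $3$-connected, since a smallest cut of size at most two would leave two pockets of $G$. Also each $A_i$ is stable: if $u,u'\in A_i$ are adjacent, then \ref{pocket} applies to the pocket $V(H)\sm\{u,u'\}$.

Every lobe of $H$ meets $N$, and so is good by \ref{good}. Let $B=H$ if $H$ is $4$-connected. Otherwise let $B$ be the torso of a minimal lobe $Y$, with $\partial Y$ marked as well. This gives a sound pair. No $4$-cluster of $B$ is rooted in $A_1\cup A_2$, because we could add $\{k_1,k_2\}$ and $\{k_3\}$ to it. The same holds for the other two unions.

Let $k=|A\cap V(B)|$. If $B$ is planar, then $k\ge6$ by (E), and some face has length at least $2k/3$ by \ref{FW}. Then (E) gives $6+k\ge12+2(2k/3-3)$, which is false. So $B$ is nonplanar. If it has a marked triangle, we have a candidate of type II.

Thus $B=H$ and there is no marked triangle. By \ref{FW}, $|A_i\cup A_j|\le3$ for all $i\ne j$, so $|A|\le4$. Hence (A1) and (A3) hold, and (A2) must fail. So there is a cycle $u,p,u',q$ of plain vertices, where we may assume that $u,u'\in A_1$ and $p\in A\sm A_1$. Then $p$ is adjacent to $k_1$. A common neighbour of $p,k_1$ outside $K$ is marked, and so is $u$ or $u'$, which is impossible. This proves \ref{start}.~\bbox

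\section{Excluding candidates of type I}

\begin{thm}\label{K5}
Let $(H,N)$ be a candidate of type I. Let $v\in N$ have degree at most five, or have degree six and a neighbour of degree at least six. Then $H\sm v$ has a $K_5$ minor.
\end{thm}
\Proof
Suppose not. First let $J=H\sm v$ be planar. Apply \ref{euler} with $L=N\sm\{v\}$, and let each long face give $1$ to each of its vertices in $L$. There is no marked triangle, so $x\in L$ lies on at least $2t(x)-d_J(x)$ long faces. It therefore ends with at least $3d_J(x)-14-\lfloor d_J(x)/2\rfloor$. This equals $-6,-4,-1$ for $d_J(x)=3,4,5$, and is at least $1$ for larger degrees.

Compare these amounts with the weights in $H$, giving unmarked vertices weight zero. A neighbour of $v$ falls short by at most three, and by at most two if its degree in $H$ is at least six. Of the other vertices, only one of degree four can fall short, and only by one. Since $w\ge-8$, the total is at least $-8+1-1-15$ if $d(v)\le5$, and at least $-8-1-1-17$ if $d(v)=6$. Both exceed $-28$, a contradiction.

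So by \ref{wagner}, $J$ has three lobes $Y_1,Y_2,Y_3$ with the same neighbours. Every lobe included in one of them meets $N$. Otherwise some minimal such lobe has all degrees at least six; its torso is $4$-connected and nonplanar by (E), and is a minor of $J$ since we can slide a cycle from outside.

We may assume that no vertex of $Y_1$ has degree four in $H$. Its vertices of degree four in $J$ are then marked neighbours of $v$. They are pairwise nonadjacent, and there are at most four of them, since $v$ has a neighbour in each $Y_i$. By \ref{good}, $Y_1$ is good in $(J,N\sm\{v\})$. Adding $Y_2\cup\{v\}$ and $Y_3$ to its $4$-cluster gives a $6$-cluster in $H^N$. This proves \ref{K5}.~\bbox

\begin{thm}\label{typeI}
No minimal candidate is of type I.
\end{thm}
\Proof
Suppose that $(H,N)$ is one.

\step{1}{If $xy$ is a marked edge and $d(x)\le5$, then $x,y$ have an unmarked common neighbour.}
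Suppose not, so that they have no common neighbour. Contract $xy$ to a marked vertex $r$, forming $H'$. Then $r$ has degree at least six, and every other vertex keeps its degree and its number of marked neighbours.

Suppose that $H'$ is $4$-connected and has no marked triangle. Then (A1) and (A2) persist. If one of $x,y$ has degree five and the other has degree at least six, then $w$ increases by one and at most one vertex stops being ripe. Otherwise $w$ increases by at least three. So (A3) persists, contrary to minimality.

Every lobe of $H'$ has $r$ as a neighbour, and has both $x$ and $y$ as neighbours in $H$. It also contains a marked vertex, since otherwise \ref{start} applies to its torso, which is a minor of $H'$. So all lobes are good by \ref{good}. By \ref{K5} applied to $x$, there is a core of $H'$. This is sound, has a marked triangle, and satisfies (B1). Hence some marked vertex $a$ has six neighbours of degree four in it.

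At most one of the six lies in no seam. By \ref{skeleton}, each seam consists of $a$ and an edge of the rim, so there are at least three seams. They all contain $r$, and so $a=r$. Three of the deleted lobes can be extended along the rim to form a $3$-cluster, each member of which touches $x$, $y$ and $s$. This contradicts safety, and proves (1).

\medskip
Call $v\in N$ {\em admissible} if:
\begin{itemize}
\item $v$ has degree at most six, and has at most one plain neighbour of degree five; and
\item if some $y\ne v$ has degree four, then $y$ is special, and either $v$ is plain or $v$ is adjacent to $y$.
\end{itemize}

\step{2}{Absorbing an admissible vertex gives a sound pair with no marked triangle.}
Suppose that this fails for $v$, and let $(J,N')$ be the new pair. Write $y$ for the vertex of degree four in $H$ different from $v$, if there is one. By (1), $y$ has just one unmarked neighbour, which is adjacent to its other three neighbours. So if $y$ has degree three in $J$, it lies in a triangle of $N'$.

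By (1) and admissibility, at most five vertices have degree four in $J$, and at most one of them is plain in $(J,N')$. Such a plain vertex has at most one neighbour in $N\sm\{v\}$. Every lobe of $J$ contains a neighbour of $v$, so all lobes are good in $(J,N')$ by \ref{good}.

By (1) and \ref{K5}, $J$ has a core $B$. Choose it to be the torso of a minimal lobe if possible. It is sound, has a marked triangle and satisfies (B1), so some marked vertex $a$ has at least six neighbours of degree four in $B$. Call these {\em corners}. Let $C$ be the rim and $X$ the set given by \ref{skeleton} for $B$, and orient $C$.

We define some disjoint sets, called {\em posts}. For each seam, take a deleted lobe attached to it, together with the first vertex of its edge in $C$. Also take each corner that lies in no seam. Every post touches $a$ and $X$ in $H$, and every post except possibly $\{y\}$ touches $v$. Any selection of posts can be extended along $C$, using the deleted lobes in place of added edges, so that consecutive posts touch. We always assume that this has been done.

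There do not exist four posts $P_1,\ldots,P_4$, in cyclic order, that all touch both $v$ and $s$ in $H^N$. For then
$$X\cup P_1,\quad \{a\}\cup P_2,\quad P_3,\quad P_4,\quad \{v\},\quad \{s\}$$
would be a $6$-cluster.

If $B$ is the torso of a minimal lobe, then at least four corners lie in no seam. They are in $N$, and at least three are adjacent to $v$. So $v$ is special, and by admissibility all four are adjacent to $v$, a contradiction. Thus all minimal lobes have planar torsos. By (E), every lobe of $J$ therefore contains a vertex of degree three or at least three vertices of $N$. In particular all posts touch $s$. Since there are six corners, exactly three posts touch $v$.

Suppose that $\{y\}$ is a fourth post $P_1$. As $y$ has three neighbours in $N$, we have $a\in N$. Then $X\cup P_1$, $P_2\cup\{v\}$, $P_3$, $P_4$, $\{a\}$, $\{s\}$ is a $6$-cluster, a contradiction.

So there are three seams, with disjoint edges $c_1c_1'$, $c_2c_2'$, $c_3c_3'$ in this order on $C$. Let their lobes be $Y_1,Y_2,Y_3$. We may assume that $Y_2,Y_3$ contain no vertex of degree three. They are then good in $(J,N\sm\{v\})$ by \ref{good}, since the neighbours of $v$ in $N$ are pairwise nonadjacent.

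The graph $H^N[Y_1\cup\{v,s,c_1,c_1'\}]$ has two disjoint paths from $\{v,s\}$ to $\{c_1,c_1'\}$. Otherwise some $z\in Y_1$ separates these sets. The part of $Y_1$ on the side of $\{v,s\}$ has all its neighbours in $H$ among $z,a,v$, and so is empty. Hence $z$ is the only vertex of $N$ in $Y_1\cup\{c_1,c_1'\}$. But $Y_1$ contains three vertices of $N$ or the special vertex $y$, a contradiction.

By symmetry we may assume that these are a path $P$ from $v$ to $c_1$ and a path $Q$ from $s$ to $c_1'$. Take the $4$-cluster provided by $Y_3$, rooted at $\{a,s,c_3,c_3'\}$. Extend the set containing $c_3$ along $C$ until it touches $c_2'$, and the set containing $c_3'$ until it touches $c_1$. Adding
$$V(P)\cup Y_2\cup\{c_2'\}\quad\text{and}\quad X\cup(V(Q)\sm\{s\})$$
gives a $6$-cluster. This proves (2).

\step{3}{Let $v$ be admissible, with at most one neighbour of degree five, and let $v$ have minimum degree in $H$. Then absorbing $v$ gives a pair that violates (A3).}
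By (2) and minimality, it suffices to check (A1) and (A2). At most one vertex drops to degree four. By (1) it has a newly marked neighbour, whose degree is at least six, so (A1) holds. A cycle violating (A2) must contain a neighbour of $v$. If $d(v)\le5$, this vertex has a newly marked neighbour by (1), so is special. If $d(v)=6$, the whole cycle consists of neighbours of $v$ in $N$, and these are pairwise nonadjacent. This proves (3).

\medskip
Absorbing $v$ removes its weight, gains one for each unmarked neighbour, and loses two for each marked neighbour of degree five or six. For a plain vertex of degree four the change is at least $3+2-4$. So by (3) there is no such vertex.

Let $y$ be special, with degree at most five. Call a marked neighbour $n$ of $y$ a {\em trigger} of $y$ if some unmarked vertex is adjacent to $y$, to $n$, and to another marked neighbour of $y$. By (1), at most one marked neighbour of $y$ is not a trigger, and all are triggers if $d(y)=4$. Absorbing a trigger creates a marked triangle, so by (2) no trigger is admissible. A ripe vertex would have a plain trigger of degree five, which is admissible. Hence no vertex is ripe, and $w\ge-6$.

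Suppose that $d(y)=4$. Each trigger of $y$ with degree at most six has two plain neighbours of degree five, since it is not admissible; and it has degree six, since it is not ripe. So (3) applies to $y$. The change in $w$ is nonnegative unless all three triggers have degree six. In that case the change is $-2$, no vertex of degree four remains, and all three triggers become ripe. (Their plain neighbours stay plain, because no marked triangle is created.) In either case (A3) holds, a contradiction.

So $H$ has minimum degree at least five. Every plain vertex of degree five has two neighbours of degree five, by (3), since otherwise absorbing it changes $w$ by at least $1+3-4$. Let $y$ be special with degree five. As before, a trigger of degree at most six would have degree six and a plain neighbour of degree five, which is now impossible. So all triggers of $y$ have degree at least seven, and absorbing $y$ changes $w$ by at least $1+1-2$, contrary to (3).

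By (A2), then, $H$ has minimum degree at least six. By \ref{start} some vertex has degree six. Absorbing it leaves total weight at least $-6$, contrary to (3). This proves \ref{typeI}.~\bbox

\section{Excluding fans and wheels}

From now on $(H,N)$ is a minimal candidate. It has type II by \ref{typeI}. Let $\Delta$ be a marked triangle.

\begin{thm}\label{six}
Let $\Delta\subseteq N_0\subseteq N$, where all vertices outside $N_0$ have degree at least seven. Then every nonempty subset of $V(H)\sm N_0$ has at least six neighbours, and $|N_0|\ge6$.
\end{thm}
\Proof
By \ref{start}, $N_0\ne\Delta$, so $H^{N_0}$ is $4$-connected. Suppose that a nonempty set $Y\subseteq V(H)\sm N_0$ has at most five neighbours. The complement of the component of $H^{N_0}\sm Y$ containing $s$ is a pocket disjoint from $N_0\cup\{s\}$, and \ref{pocket} gives a smaller candidate. Finally $N_0\ne V(H)$, since $H$ has a $K_5$ minor. This proves \ref{six}.~\bbox

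Fix a skeleton $F$, and let $X=V(H)\sm V(F)$.

\begin{thm}\label{fan}
Every marked vertex has at most three marked neighbours.
\end{thm}
\Proof
Suppose that $a\in N$ has at least four. Let $C$ be the rim and $J=H\sm a$. If $J$ is planar then $C$ bounds a face. The vertices of $X$ have degree at least six in $J$, so (E) gives $\sum_{x\in V(C)}(4-d_J(x))\ge6$, contrary to (B2). So $J$ is nonplanar.

No $3$-cut of $J$ leaves three components. For each component would meet $C$ by \ref{six}, so the cut would lie in $C$; but $X$ is connected and has all vertices of $C$ as neighbours.

Let $Z$ consist of four marked neighbours of $a$, with as many of degree four as possible. By safety, no $4$-cluster of $J$ is rooted at $Z$. By \ref{FW} and the previous paragraph, some lobe $Y$ of $J$ disjoint from $Z$ has a nonplanar torso. Choose $Y$ minimal, with neighbours $t_1,t_2,t_3$ in $J$.

Extend three disjoint paths from $Z$ to $\{t_1,t_2,t_3\}$ to a partition of $J\sm Y$ into connected sets, and contract these sets in $H$. We obtain a smaller safe pair, with graph $H'$ say. Here $a,t_1,t_2,t_3$ are marked and $a$ is adjacent to each $t_i$. We may assume that $t_1t_2$ and $t_2t_3$ are edges. Contracting $at_1$ shows that $H'$ is nonplanar.

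Every nonempty subset of $Y$ has at least four neighbours in $H'$. So a cut of $H'$ of size at most three has the form $\{a,t_2,z\}$ and separates $t_1$ from $t_3$. Then $Y\sm\{z\}$ consists of at most one lobe of $J$ attached to $\{t_1,t_2,z\}$ and at most one attached to $\{t_2,t_3,z\}$. Their torsos are planar by minimality, and hence so is the torso of $Y$, a contradiction. Thus $H'$ is $4$-connected.

Condition (B1) is inherited. All special vertices of $(H,N)$ in $Y$ are adjacent to $a$. So by (B1), (B2) and the choice of $Z$, at most two vertices of $Y$ have degree four. A vertex violating (B2) in $H'$ would be one of $a,t_1,t_2$ by \ref{skeleton}, and so has at most five neighbours of degree four. We have a smaller candidate, a contradiction. This proves \ref{fan}.~\bbox

By \ref{skeleton} and \ref{fan}, the set of special vertices is a disjoint union $\Delta\cup\Delta'$, where $\Delta'$ is a triangle or has at most one vertex. A {\em wheel} is a plain vertex of degree five whose neighbours induce a cycle.

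\begin{thm}\label{wheel}
Let $z$ be a wheel. Then $H\sm z$ is nonplanar. Moreover, some marked neighbour of $z$ is special, or has degree four, or has no marked neighbour other than $z$.
\end{thm}
\Proof
Let $Z$ be the cycle of neighbours of $z$. In each outcome of \ref{skeleton}, deleting a vertex outside $\Delta$ together with its neighbours leaves $F$ connected. By \ref{six}, every component of $H\sm(V(Z)\cup\{z\})$ meets $N$, so there is only one component. If $H\sm z$ were planar, $Z$ would bound a face and $H$ would be planar. This proves the first assertion.

Suppose that the second fails, and absorb $z$. Its marked neighbours become special, all special vertices stay special, and all degrees are at least four. Every lobe meets $Z$, so there are no three disjoint pairwise nontouching lobes. By \ref{wagner} there is a core $B$, and it has at most two seams. A lobe meeting no marked triangle has at most four vertices of degree four, at most one of them plain. So all lobes are good, and $B$ is sound and satisfies (B1). Hence some marked vertex $a$ of $B$ has six neighbours of degree four, which we again call corners. Each seam contains $a$, and so contains at most two corners.

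If there are two seams, then $B$ contains two or three vertices of $Z$, all in seams. In the first case both lie in both seams, and in the second they form a marked triangle of $B$. Either way $a\in V(Z)$.

Suppose that $a\in N$. By \ref{fan}, at most three corners lie in no seam, so there are two seams. Then $a$ is a plain neighbour of $z$ in $(H,N)$, and so at most one corner lies in no seam, a contradiction.

Suppose that $a\notin N$. A corner in no seam lies on the rim of $B$, as do all its neighbours in $N\sm\{z\}$. So it is not special in $(H,N)$. It is therefore the plain vertex of degree four, or one of the at most two neighbours of $z$ in $N$. Hence there are two seams, and the second possibility does not arise. Again there are at most five corners. This proves \ref{wheel}.~\bbox

A {\em leader} is a plain vertex of degree at most six that has minimum degree among the plain vertices, and has at most one plain neighbour of degree five.

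\begin{thm}\label{leader}
There is a leader.
\end{thm}
\Proof
The plain vertices induce a forest, by \ref{skeleton}. So, using (B1), it suffices to find a plain vertex of degree at most six. Suppose that there is none. By \ref{six} with $N_0=\Delta\cup\Delta'$, the set $\Delta'$ is a triangle and $H\sm\Delta'$ is $3$-connected.

Choose a minimal nonempty set $Y\subseteq V(H)\sm N_0$ whose neighbour set $T$ in $H\sm\Delta'$ has size three. Extend three disjoint paths from $\Delta$ to $T$ to a partition of $H\sm(\Delta'\cup Y)$ into connected sets, and contract these. We obtain a minor of $H^N$ consisting of $\Delta'$, $s$, and a $4$-connected graph $B$ on $Y\cup T$. In it, $T$ is a triangle and $s$ is adjacent to all of $T\cup\Delta'$.

Let $\Delta'=\{x,y,z\}$, and suppose that $x,y$ have two common neighbours $u,u'\in Y$. If $z$ is adjacent to both, take a cycle of $B$ through $u$, $u'$ and a vertex of $T$. Split it into three paths, one containing each of these vertices, and add $s$ to the last. With $x,y,z$ this gives a $6$-cluster. So $z$ has a neighbour $z'\ne u,u'$ in $B$. If $B$ is planar, at most one face contains $u,u',z'$, and it misses a vertex of $T$. Hence by \ref{FW} some $4$-cluster of $B$ is rooted at $\{u,u',z',t\}$, where $t\in T$. Add $z$ to the set containing $z'$, and $s$ to the set containing $t$. With $x,y$ this gives a $6$-cluster.

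Thus any two vertices of $\Delta'$ have at most one common neighbour in $Y$. In $B$, all vertices of $Y$ therefore have degree at least six, except for at most three of degree five or a single one of degree four. So $B$ is nonplanar by (E), and absorbing $\Delta'$ gives a smaller candidate. This proves \ref{leader}.~\bbox

In the next statement and its proof, ``plain'' and ``special'' refer to $(H,N)$.

\begin{thm}\label{torso}
Let $H'$ be obtained from $H$ by deleting a leader $v$, or by contracting to a vertex $r$ a marked edge whose ends have no common neighbour. Let $J$ be one of the following:
\begin{itemize}
\item the torso of a minimal lobe of $H'$ containing no special vertex;
\item in the case of contraction, $H'$ itself, provided that it is $4$-connected and every special vertex is in $\Delta$ or is an end of the contracted edge.
\end{itemize}
Then $J$ is $4$-connected and nonplanar.
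\end{thm}
\Proof
Only special vertices can have degree three in $H'$, so $J$ is $4$-connected. Suppose that it is planar. Let $T$ be the neighbour set of the lobe, or the image of $\Delta$, respectively. Let $Y=V(J)\sm(T\cup\{r\})$, ignoring $r$ in the case of deletion. Apply \ref{euler} with $L=N\cap Y$, and let each long face give $1$ to each of its vertices in $L$. Each long face keeps at least $2$.

Each vertex of $T$ has $b\ge-6$, and $T$ bounds a face with $c=1$. At most one vertex outside $T$ has degree four, so $J$ is not the octahedron. Hence some vertex of $T$ has degree at least five or lies on a long face. So $T$ and the faces together hold at least $-15$.

For $x\in Y$, let $\beta(x)$ be the amount it now holds, increased by two if $x$ is adjacent to $v$. Then $\beta(x)\ge0$ for $x\notin L$. For $x\in L$, $\beta(x)$ equals $3d_H(x)-14$, minus the number of its neighbours in $L\cup\{v\}$, plus the number of its long faces. So $\beta(x)\ge3d_H(x)-16$.

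Call $x\in L$ {\em exceptional} if $d_H(x)=5$ and either $x$ is adjacent to $v$ or to a plain vertex of degree four, or $x$ forms a triangular face with two vertices of $T$. There are at most four exceptional vertices, and none if $d_H(v)=6$. An unexceptional vertex of $L$ with degree five, with no long face, and with all its marked neighbours in $L$, is a wheel of $H$.

Let $z\in L$ be unexceptional, with degree five and $\beta(z)<0$. Then $\beta(z)=-1$, and $z$ is a wheel with two neighbours in $L$. By \ref{wheel}, one of them, say $y$, has no other marked neighbour. So $\beta(y)\ge0$. By \ref{wheel} again, $y$ is not a wheel, and so $\beta(y)\ge1$ unless $y$ is exceptional. Move $1$ from $y$ to $z$. After all such moves, $\beta\ge0$ on $Y$, except that exceptional vertices have $\beta\ge-1$ and a vertex of degree four in $H$ has $\beta\ge-4$.

In the case of deletion, $Y$ has no vertex of degree four in $H$, and contains at most $d_H(v)-1$ neighbours of $v$. The total in \ref{euler} is then at least $-15-4-8$ if $d_H(v)\le5$, and at least $-15-10$ otherwise. In the case of contraction, $b(r)\ge-2$ if $r\notin T$, and the total is at least $-15-4-4-2$. All these exceed $-28$. This proves \ref{torso}.~\bbox

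\begin{thm}\label{claw}
If $c$ is special and lies in no marked triangle, then $c$ has an unmarked common neighbour with each of its marked neighbours.
\end{thm}
\Proof
Here $\Delta'=\{c\}$. Suppose that $c$ has no common neighbour with its marked neighbour $n$, and contract $cn$. The new vertex has degree at least six, and no other degree changes. If the result is not $4$-connected, take a minimal lobe disjoint from the image of $\Delta$, and pass to its torso by sliding that triangle. In either case \ref{torso} shows that we have a sound pair with a marked triangle and a nonplanar graph. It satisfies (B1) and has at most four vertices of degree four, so it is a smaller candidate. This proves \ref{claw}.~\bbox

\section{The last step}

By \ref{start}, the following implies \ref{clique} and hence \ref{main}.

\begin{thm}\label{none}
There is no candidate.
\end{thm}
\Proof
Suppose that there is one, and keep the notation of the previous section. Let $v$ be a leader, chosen to be a wheel if possible. Let $d=d_H(v)$ and $J=H\sm v$.

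\step{1}{Every lobe of $J$ contains a special vertex of $(H,N)$, and $J$ is planar.}
Absorb $v$. By \ref{claw}, special vertices stay special, and every vertex that drops to degree three now lies in a marked triangle. At most one vertex outside $\Delta\cup\Delta'$ has degree four in $J$, and it has at most one neighbour in $N\sm\{v\}$. So all lobes are good by \ref{good}, and every core is sound and satisfies (B1). By minimality, every core violates (B2).

If some lobe misses $\Delta\cup\Delta'$, then \ref{torso} gives a core with at most four vertices of degree four, which is impossible. So every lobe meets one of the two cliques $\Delta,\Delta'$. In particular, no $3$-cut leaves three components.

If $J$ is nonplanar, it therefore has a core by \ref{wagner}. Each deleted lobe meets $\Delta$ or $\Delta'$, and the rest of that clique lies in its seam. So the vertices of degree four in the core, with at most one exception, lie in two marked cliques of size at most three. A vertex violating (B2) lies in every marked triangle, and so has at most five neighbours of degree four, a contradiction. This proves (1).

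\medskip
We return to the marks of $(H,N)$. Call the vertices of degree at least three in $F$ {\em nodes}, and its other vertices {\em links}. Special vertices are nodes, and no link lies in a triangle of $F$. Every induced cycle of $F\sm v$ bounds a face of $J$, because $X$ is connected and has all vertices of $F$ as neighbours. Call a link $z\ne v$ {\em poor} if it has degree five, is not adjacent to $v$, and lies on no long face of $J$.

\step{2}{Every poor link $z$ is a wheel. If $d\ge5$, then $z$ has no special neighbour.}
The neighbours of $z$ form a cycle. If it has a chord $pq$, then $\{z,p,q\}$ is a $3$-cut of $J$, which by (1) separates two nodes. At most one of $p,q$ is in $F$. So deleting $z,p,q$ destroys just one vertex or one edge of the $3$-connected graph of which $F$ is a subdivision, and the same is true of deleting $v$. The remaining nodes therefore lie in one component, a contradiction. So $z$ is a wheel, and $d\le5$. If $d=5$ and $z$ has a special neighbour, then $z$ is a leader. Hence $v$ is a wheel, contrary to (1) and \ref{wheel}. This proves (2).

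\medskip
Let $L=V(F)\sm\{v\}$. Give each $x\in L$ the {\em charge} $3d_H(x)-14-d_F(x)$. Add $3/2$ for each long face of $J$ containing $x$, and $1/3$ for each triangular face within $L$ containing $x$. Deleting $v$ reduces the quantity $b$ of \ref{euler} by two at each of its neighbours, and all vertices of $X$ have degree at least seven in $H$. So the total charge $\Sigma$ satisfies
\begin{equation}\tag{$*$}
\Sigma+\frac72\sum_{f\text{ long}}(|f|-4)\le 2d-28.
\end{equation}

Now move one unit of charge to each poor link $z$. Take it from a special neighbour of $z$ if there is one. Otherwise, by \ref{wheel}, $z$ has a marked neighbour $y$ with no other marked neighbour, and we take it from an unmarked neighbour of $y$ in $F$.

\step{3}{The charges now satisfy the following bounds.
\begin{itemize}
\item A marked link has at least $2$ if its degree is at least six. Otherwise it has at least $0$, except that when $d\le5$, one neighbour of $v$ may have only $-1$.
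\item An unmarked vertex of $L$ has at least $1$, plus $1$ for each of its neighbours in $F$ that equals $v$ or is adjacent to a marked node.
\item A node of degree at least four in $F$ has at least $-3$.
\item Any other marked node has at least $-14/3$. If it is not adjacent to $v$, it has at least $-13/3$, and at least $-19/6$ unless it lies in two triangles of $F$.
\end{itemize}}
The first bound holds because $v$ is a leader. An unmarked vertex starts with at least $4$, and pays at most once through each of its at most three neighbours in $F$. It pays nothing through the neighbours listed in the second bound. A node $a$ with $d_F(a)\ge4$ starts with at least $2d_F(a)-11$, and pays nothing since it is adjacent to no link.

Let $x$ be a marked node with $d_F(x)=3$. Suppose that $d_H(x)=4$, so that its charge is $-5$ before faces are counted. At $x$ there are two faces lying between consecutive neighbours in $L$, or one if $x$ is adjacent to $v$. Each is long or is a triangle of $F$. Every link in $L$ adjacent to $x$ lies on one of these faces, so is not poor. The bounds follow.

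Now let $d_H(x)\ge5$. If $x$ lies in a triangle of $F$, it pays at most once and keeps at least $-3$. If $d_H(x)\ge6$, it keeps at least $-2$. Otherwise, if $x$ is adjacent to $v$ it keeps at least $-4$; and if not, two of its neighbours in $L$ share a long face with it, and it keeps at least $-3/2$. This proves (3).

\step{4}{$F$ is a subdivided prism, all six nodes are marked, and $v$ is a link.}
By $(*)$, $\Sigma\le-16$, and $\Sigma\le-18$ if $d\le5$.

Suppose that some node $a$ has degree at least four in $F$. By \ref{fan}, at most three other nodes are marked, and some node adjacent to $a$ is unmarked. The nodes therefore have total charge at least $-3-14+2=-15$. The links have total at least $0$, or at least $-1$ if $d\le5$, a contradiction.

Next suppose that some node lies in two triangles of $F$. Then $F$ is $K_4$ with one edge subdivided, and $v$ is a link. Since $|N|\ge6$, some neighbour of $v$ in $F$ is a link. It has charge at least $-1$, and at least $2$ if $d=6$. The nodes and the other neighbour of $v$ in $F$ have total at least $-26/3-19/3-3/2=-33/2$. Again this is a contradiction.

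So each marked node has at least $-19/6$ and each other vertex of $L$ at least $0$, apart from a shortfall of at most $3/2$ at each of the at most two marked neighbours of $v$. If $L$ contains at most four marked nodes, then $\Sigma\ge-38/3-3>-16$. If it contains exactly five, the sixth node is unmarked, since $v$ is plain. That node has at least $3$, and so $\Sigma\ge-95/6>-16$. This proves (4).

\medskip
Let $v$ lie on the path of $F$ joining the nodes $x$ and $y$. Let the triangles be $xx_1x_2$ and $yy_1y_2$, where $x_i$ is joined to $y_i$ by a path of $F$. The other two paths, with $x_1x_2$ and $y_1y_2$, form a cycle $C$ bounding a long face.

\step{5}{We may assume that $y$ is not adjacent to $v$.}
Suppose that both $x$ and $y$ are. By (E),
$$\sum_{u\in X\cup\{x,y\}}(6-d_J(u))+\sum_{u\in V(C)}(4-d_J(u))\ge6.$$
The vertices $x,y$ contribute at most three each, and all other terms are nonpositive. So equality holds throughout. Hence all six nodes have degree four in $H$, the cycle $C$ has no link, and every vertex of $X$ is adjacent to $v$. Let $m=|X|=d-2$. Summing degrees over $X$ gives $7m\le m(m-1)+m+6$, which is false for $m=2,3,4$. This proves (5).

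\medskip
Define the {\em excess} of a node to be its charge plus $19/6$, that of a link to be its charge, and that of a long face $f$ to be $\frac72(|f|-4)$. By $(*)$, the total excess is at most $2d-9$, which is $-1,1,3$ for $d=4,5,6$. Only $x$, if it is adjacent to $v$, and one link adjacent to $v$ can have negative excess. A node $u$ on $C$ pays nothing, so its excess is at least $3(d_H(u)-4)$, plus $3/2$ for each of its long faces other than $C$.

If $d_H(y)\ge5$, then by (2) the excess of $y$ is at least $3/2$, or at least $1/2$ when $d=4$. If $d_H(y)=4$, then some edge $yy_i$ lies on a long face, which gives $y_i$ an excess of $3/2$. So this end contributes at least $1/2,3/2,3/2$ for $d=4,5,6$.

Suppose that $x$ is not adjacent to $v$. The two neighbours of $v$ in $F$ are then links, with total excess at least $1,1,4$ in the three cases. This is too much.

So $x$ is adjacent to $v$, and has excess at least $-3/2$. The other neighbour of $v$ in $F$ has excess at least $-1,-1,2$. The contributions so far sum to at least $-2,-1,2$. A further $3$ would therefore give a contradiction in every case.

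We gain at least $3$ if $C$ has a link, or if one of $x,x_1,x_2,y_1,y_2$ has degree at least five in $H$. So $C$ has length four and these five nodes have degree four. Each of the edges $xx_1,xx_2,x_1y_1,x_2y_2$ lies on one face different from $C$ and $xx_1x_2$. If this face is long, it gives $3/2$ to both ends of the edge. We have not counted this yet, because $y_i$ has degree four and so the edges $yy_i$ and $x_iy_i$ share no face. Hence all four of these faces are triangles.

Let $u$ be the unique neighbour of $x$ in $X$. The four triangles show that $u$ is also the unique neighbour in $X$ of each of $x_1,x_2,y_1,y_2$. Then $\{x,y,u\}$ separates $V(C)$ from $v$, contrary to the $4$-connectivity of $H$. This proves \ref{none}.~\bbox

\end{document}
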